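# A sharp compression barrier for planar strain-gradient elasticity at large strains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planar hyperelastic bodies of second grade are considered with the classical, quadratic strain-gradient energy. This is the borderline case left out by the Healey–Krömer theorem: finite energy gives neither continuity of the deformation gradient nor a lower bound on its determinant. The stored energy is $W_0(F)+h(\det F)$, where $W_0$ has polynomial growth and may be nonconvex, and $h$ is a convex barrier satisfying a mild non-oscillation condition. The barriers which exclude total compression in energy minimizers are identified exactly. If $\int_0^1\log(1+h)=\infty$, then every minimizer is regular in the interior, has an everywhere positive Jacobian and solves the Euler–Lagrange equations, for data of any size. If the integral is finite, there are smooth loads under which every minimizer degenerates and a Lavrentiev gap occurs. The main tool is a cut-off in mixed Lagrangian/Eulerian variables which does not increase the barrier energy.

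## 1. Introduction

Strain-gradient theories go back to Toupin [14] and Mindlin, cf. [10]. They are used to describe size effects, localization and phase boundaries in solids. In the usual version, the energy is quadratic in the second gradient of the deformation $y$:
$$
\mathcal E(y)=\int_\Omega \mathscr H(\nabla^2y)+W(\nabla y)-f\cdot y\,dx. \tag{1.1}
$$
At large strains, $W(F)$ has to blow up as $\det F\to0+$. Minimizers exist without any convexity of $W$, cf. [2]. It is much less clear whether their Jacobian stays away from zero and whether they satisfy the Euler–Lagrange equations. For simple materials, these two questions are among Ball's open problems [1].

For second-grade materials in dimension $d$, Healey and Krömer [6] answered both questions when the energy controls $|\nabla^2y|^p$ with $p>d$ and $(\det\nabla y)^{-q}$ with $q\ge pd/(p-d)$. The Jacobian is then Hölder continuous, and integrability of its negative power prevents it from vanishing. This has become a standard tool, see e.g. [8, 9]. It does not apply to (1.1), not even in the plane, where $p=d=2$ is critical. A quadratic energy can be retained at the price of raising its order to $2+\gamma$ with $\gamma>d/2-1$, cf. [12, Lemma 1].

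For $p\le d$, the results known to us concern all deformations of finite energy. Campbell, Hencl, Menovschikov and Schwarzacher [4] estimate the dimension of the set where the Jacobian vanishes, and Hencl and Mohanta [7] prove injectivity in the plane. Whether *minimizers* behave better than general finite-energy maps is posed as an open problem in [4]. The lack of a determinant bound in the quadratic model is pointed out again, in three dimensions, in [13, Remark 4.3]. For planar simple materials with rapidly growing barriers, equilibrium equations in a weaker form were derived in [5].

We solve this problem for (1.1) in the plane, with $W(F)=W_0(F)+h(\det F)$. Under the assumptions (2.2) below, minimizers have a locally positive lower bound on the Jacobian for all data if and only if
$$
\int_0^1\log\big(1+h(J)\big)\,dJ=\infty. \tag{1.2}
$$
For $h(J)=\exp(J^{-\beta})$, this means $\beta\ge1$. In contrast to [6], the conclusion is false for general finite-energy maps, whatever the barrier (Remark 1). Minimality has to be used, and there are three obstacles.

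First, comparison maps obtained by linear interpolation do not preserve the sign of the Jacobian. Even a small relative loss in the Jacobian can increase $h$ by an unbounded factor. We use the partial hodograph variables $(y_1,x_2)$, in which the barrier energy is a convex function of the densities of reference area and of deformed area. We then replace these densities by products of one-dimensional marginals. The hodograph transformation and the convexity of perspective functions are classical. To our knowledge, the resulting cut-off is new.

Second, this construction needs $\nabla y$ to be uniformly close to a nonzero matrix on an annulus, whereas the energy controls only its mean oscillation. We truncate the barrier and bridge the gap by an induction that runs from small scales to large ones.

Third, one needs a single annulus on which the mean oscillation of $\nabla y$ is small compared with its size. Condition (1.2) provides one, by F. Riesz's rising-sun argument. Widman's hole filling [15] then gives Hölder continuity, and the argument of [6] applies.

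The paper is organized as follows. Section 2 contains the model and the main result. The cut-off is constructed in Section 3. Sufficiency of (1.2) is proved in Section 4, and necessity in Section 5.

We write $H^k=W^{k,2}$, $t^\pm=\max(\pm t,0)$, and $B_r(x)$ for open discs, with $B_r=B_r(0)$. The Euclidean norm of a tensor is $|\cdot|$, and $\|\cdot\|_{\rm op}$ is the operator norm. The remaining notation is listed in Table 1.

| symbol | meaning |
|---|---|
| $y$, $F=\nabla y$, $J=\det F$ | deformation, its gradient, its Jacobian |
| $\mathscr H$, $W_0$, $h$ | strain-gradient energy, moderate part of $W$, barrier |
| $e(S)=\int_S\lvert\nabla^2y\rvert^2dx$ | for the map $y$ under consideration |
| $(F)_{x,r}$ | mean of $F$ over the circle $\partial B_r(x)$ |
| $\delta(r)$ | Jacobian level at scale $r$, see (4.1) |

*Table 1. Basic notation.*

## 2. Static model in the reference configuration

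**The stored energy.** Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain, let $\mathscr H$ be a positive definite quadratic form on $\mathbb R^{2\times2\times2}$, and let $f\in L^2(\Omega;\mathbb R^2)$. We put
$$
W(F)=W_0(F)+h(\det F)\ \text{ if }\det F>0,\qquad W(F)=\infty\ \text{ otherwise}. \tag{2.1}
$$

**Assumptions.** The functions $W_0\ge0$ and $h\ge0$ are of class $C^1$ on $\{\det F>0\}$ and on $(0,\infty)$, respectively. For some $C$ and $s\ge1$,
$$
W_0(F)+|DW_0(F)|\le C\big(1+|F|+1/\det F\big)^s, \tag{2.2a}
$$
$$
h\text{ is convex and nonincreasing},\quad h(0+)=\infty,\quad \lim_{J\to0+}\frac{Jh'(J)}{h(J)}\text{ exists in }[-\infty,0]. \tag{2.2b}
$$
Thus $W_0$ may be a neo-Hookean or a multi-well energy, and may contain the isochoric term $|F|^2/\det F$. The last condition in (2.2b) excludes barriers whose growth rate oscillates.

**The minimization problem.** Let $\mathscr V$ be a closed subspace with $H^2_0(\Omega;\mathbb R^2)\subset\mathscr V\subset H^2(\Omega;\mathbb R^2)$, on which $\|\nabla^2\cdot\|_{L^2}$ is equivalent to the $H^2$-norm. This covers displacement, clamped and mixed boundary conditions. Given $y_{\rm D}\in H^2(\Omega;\mathbb R^2)$ of finite energy, the problem is to
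$$
\text{minimize }\mathcal E\text{ on }y_{\rm D}+\mathscr V. \tag{2.3}
$$
A solution exists by the direct method, Rellich's theorem and Fatou's lemma.

**Definition 1.** A map $y\in H^2(\Omega;\mathbb R^2)$ is an *interior minimizer* if $\mathcal E(y)<\infty$ and $\mathcal E(y)\le\mathcal E(y+v)$ for every $v\in H^2(\Omega;\mathbb R^2)$ with compact support in $\Omega$.

Every solution of (2.3) is an interior minimizer.

**Theorem 1 (The sharp barrier).** *Let (2.2) hold.*

(a) *If (1.2) holds, then every interior minimizer $y$ belongs to $W^{3,p}_{\rm loc}(\Omega;\mathbb R^2)$ for all $p<\infty$, satisfies $\det\nabla y>0$ at every point of $\Omega$, and solves*
$$
\int_\Omega D\mathscr H(\nabla^2y)[\nabla^2v]+DW(\nabla y):\nabla v-f\cdot v\,dx=0\qquad\forall v\in C_c^\infty(\Omega;\mathbb R^2). \tag{2.4}
$$
*If $W_0$, $h$ and $f$ are smooth, then so is $y$.*

(b) *If (1.2) fails, then there are a disc $\Omega$, an arc $\Gamma\subset\partial\Omega$ and a force $f\in C_c^\infty(\Omega;\mathbb R^2)$ such that, among deformations with $y(x)=x$ on $\Gamma$,*
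$$
\min\mathcal E<\inf\big\{\mathcal E(y):\ \operatorname{ess\,inf}_{\omega}\det\nabla y>0\ \text{ for every open }\omega\Subset\Omega\big\}<\infty. \tag{2.5}
$$
*In particular, no minimizer has a Jacobian that is locally bounded away from zero.*

**Corollary 1 (Injective equilibria).** *Let (2.2) and (1.2) hold. Let $y_{\rm D}$ be injective on $\overline\Omega$ and let $\mathscr V\subset H^1_0(\Omega;\mathbb R^2)$. Then every solution of (2.3) is a $C^2$-diffeomorphism of $\Omega$ onto $y_{\rm D}(\Omega)$ and solves (2.4).*

*Proof.* By Theorem 1, $y$ is an orientation-preserving local $C^2$-diffeomorphism, continuous on $\overline\Omega$. So the number of preimages of a point outside $y_{\rm D}(\partial\Omega)$ equals the degree of $y_{\rm D}$ at that point. It is therefore one in $y_{\rm D}(\Omega)$ and zero outside $y_{\rm D}(\overline\Omega)$. The open set $y(\Omega)$ lies in the interior of $y_{\rm D}(\overline\Omega)$, which is $y_{\rm D}(\Omega)$ by invariance of domain. ∎

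**Remark 1 (Minimality is needed).** For every $h$ there are finite-energy homeomorphisms whose Jacobian vanishes at a point. Take $y(x)=\gamma(-\log|x|)x$, where $\gamma$ is a mollified monotone function decreasing to zero sufficiently slowly. Then $\det\nabla y\ge\gamma^2$, while $|\nabla^2y|\le C(|\gamma'|+|\gamma''|)/|x|$ is square integrable.

**Remark 2 (Scope).** Theorem 1(a) is an interior statement, and nothing is claimed in three dimensions. In (2.3) no global injectivity constraint is imposed, and the minimizers in (b) are close to a branched double cover. Whether a barrier weaker than (1.2) suffices for globally injective minimizers remains open.

## 3. A cut-off in mixed Lagrangian/Eulerian variables

In this section, $C$ denotes absolute constants. Let $g:\mathbb R\to[0,\infty)$ be convex and nonincreasing. Assume that it is affine with slope $-\Lambda$ on $(-\infty,J_0]$, where $J_0>0$. Its perspective function is
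$$
\hat g(a,b)=a\,g(b/a)\ \text{ for }a>0,\qquad \hat g(0,b)=\Lambda b^-.
$$
It is convex and positively 1-homogeneous on $[0,\infty)\times\mathbb R$, hence subadditive.

**Lemma 1 (Cut-off).** *There is an absolute constant $\varepsilon_0\in(0,1/100]$ with the following property. Let $y\in C^2(\overline{B_4};\mathbb R^2)$, let $F_0=\operatorname{diag}(1,\sigma)$ with $|\sigma|\le1$, and let $0<\tau\le1/4$. Assume one of the following alternatives.*

(i) *$|\nabla y-F_0|\le\varepsilon_0$ on $B_4$. In this case put $R=\tau\,e(B_4)$.*

(ii) *$|\nabla y-F_0|\le\varepsilon_0$ on $B_4\setminus B_\tau$, and a number $K\ge1$ satisfies $\tau K^2\le\varepsilon_0$ together with*
$$
J_0\ge1/K\qquad\text{or}\qquad\int_{B_4}g(J)\,dx<|B_\tau|\,g(1/K). \tag{3.1}
$$
*In this case put $R=\tau K^2$.*

*Then there are an open set $D$ with $B_1\subset D\Subset B_4$ and a map $\tilde y\in W^{2,\infty}(B_4;\mathbb R^2)$, equal to $y$ outside a compact subset of $D$, such that $|\nabla\tilde y|\le C$ on $D$ and*
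$$
\int_Dg(\det\nabla\tilde y)\,dx\le\int_Dg(J)\,dx, \tag{3.2}
$$
$$
\int_D|\nabla^2\tilde y|^2dx\le C\big(e(B_4\setminus B_\tau)+R\big). \tag{3.3}
$$

The constants depend neither on $g$ nor on $\sigma$, which may vanish. In case (ii), no bound on $\nabla y$ is assumed in $B_\tau$.

*Proof.* There are five steps.

*Step 1 – hodograph variables.* After adding a constant, $y(\tau,0)=(\tau,0)$. The function $y_1-x_1$ is $2\varepsilon_0$-Lipschitz on $B_4$ in case (i), and on $B_4\setminus B_\tau$ in case (ii). Extend it from that set to a $2\varepsilon_0$-Lipschitz function $u$ on $\mathbb R^2$, and put
$$
\pi(x)=(x_1+u(x),x_2).
$$
This is a bi-Lipschitz homeomorphism of the plane with $|\pi(x)-x|\le2\varepsilon_0(|x|+\tau)$. In particular, $\pi^{-1}$ maps $\{2\tau\le|z|\le3\}$ into $\{\tau<|x|<4\}$.

Put $Q=(-2,2)^2$, $S=Q\setminus[-1,1]^2$ and $D=\pi^{-1}(Q)$. Write $\pi^{-1}(z)=(X(z),z_2)$ and
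$$
w=y_2\circ\pi^{-1},\qquad a=\partial_1X,\qquad b=\partial_2w.
$$
The following holds on $Q$ in case (i), and on $Q\setminus B_{2\tau}$ in case (ii). The functions $X,w$ are of class $C^2$, we have $y\circ\pi^{-1}=(z_1,w)$, and
$$
dx=a\,dz,\qquad J=b/a,\qquad g(J)\,dx=\hat g(a,b)\,dz, \tag{3.4}
$$
$$
\|(X,w)-(z_1,\sigma z_2)\|_{W^{1,\infty}}\le C\varepsilon_0,\qquad|\nabla^2X|+|\nabla^2w|\le C|\nabla^2y|\circ\pi^{-1}. \tag{3.5}
$$

Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and $\int\chi=3$. Put $\zeta(z)=\chi(z_1)\chi(z_2)$ and
$$
P(z_2)=-\int\partial_1\zeta\,X\,dz_1,\qquad V(z_1)=-\int\partial_2\zeta\,w\,dz_2,\qquad m=\int P\,dz_2.
$$
These are the row marginal of the weighted reference area and the column marginal of the weighted deformed area. They involve only the values of $X$ and $w$ on the frame $S$. By (3.5), $P=(3+O(\varepsilon_0))\chi\ge0$ and $m=9+O(\varepsilon_0)$.

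In Steps 2 and 3 we construct a Lipschitz function $U\ge0$ with compact support in $(-2,2)$ such that
$$
\int U\,dz_1=m,\qquad\int\hat g(U,V)\,dz_1\le\int_D(\zeta\circ\pi)\,g(J)\,dx. \tag{3.6}
$$

*Step 2 – the core.* In case (i), put $\theta=\Theta=U_c=V_c=0$ and go to Step 3. In case (ii), put $\theta(z)=\zeta(z/(2\tau))$ and $\Theta=\theta\circ\pi$. The function $\Theta$ is of class $C^2$ and equals one near $\overline{B_\tau}$. Let
$$
V_c(z_1)=-\int\partial_2\theta\,w\,dz_2,\qquad m_c=-\int\partial_1\theta\,X\,dz.
$$
By (3.5), $V_c$ is supported in $[-4\tau,4\tau]$, with $|V_c|\le C\tau$ and $|V_c'|\le C$. A change of variables gives
$$
m_c=-\int x_1\partial_1\Theta\,dx=\int\Theta\,dx,
$$
so that $|B_\tau|\le m_c\le C\tau^2$.

For $\phi\in C^1(\mathbb R)$, a change of variables and an integration by parts give
$$
\int\phi\,V_c\,dz_1=-\int\phi(y_1)\,y_2\det\nabla(y_1,\Theta)\,dx=\int\Theta\,\phi(y_1)\,J\,dx.
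$$
Take first $\phi=1$, and then let $0\le\phi\le1$ approximate the indicator function of $\{V_c<0\}$. We obtain
$$
\int V_c\,dz_1=\int\Theta J\,dx,\qquad t:=\int\Theta J^-dx-\int V_c^-dz_1\ge0. \tag{3.7}
$$
With $\psi(z_1)=\chi(z_1/(2\tau))/(6\tau)$, which has unit integral, define
$$
J_*=\max\Big(J_0,\frac1{m_c}\int V_c^+\Big),\qquad U_c=\frac{V_c^+}{J_*}+\Big(m_c-\frac1{J_*}\int V_c^+\Big)\psi.
$$
Then $U_c\ge0$ and $\int U_c=m_c$.

We have $J_*\ge1/K$. This is clear if $J_0\ge1/K$. Otherwise put $\bar J=m_c^{-1}\int\Theta J$, so that $\bar J\le J_*$ by (3.7). Jensen's inequality and (3.1) give $g(\bar J)<g(1/K)$, whence $\bar J>1/K$. Consequently
$$
\operatorname{supp}U_c\subset[-4\tau,4\tau],\qquad|U_c|\le C\tau K,\qquad|U_c'|\le CK. \tag{3.8}
$$

Next we show that
$$
\int\hat g(U_c,V_c)\,dz_1\le\int\Theta\,g(J)\,dx. \tag{3.9}
$$
If $J_*=J_0$, then $V_c\le J_0U_c$, and so $\hat g(U_c,V_c)=g(0)U_c-\Lambda V_c$. The left-hand side of (3.9) is then $\int\Theta\,(g(0)-\Lambda J)\,dx$, and (3.9) follows from convexity of $g$.

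If $J_*>J_0$, then $U_c=V_c^+/J_*$, and the left-hand side equals $m_cg(J_*)+\Lambda\int V_c^-$. Since $g(J)=g(J^+)+\Lambda J^-$, Jensen's inequality and (3.7) give
$$
\int\Theta\,g(J)\,dx\ge m_c\,g\Big(J_*+\frac t{m_c}\Big)+\Lambda t+\Lambda\int V_c^-\,dz_1.
$$
As $g$ is $\Lambda$-Lipschitz, (3.9) follows again.

*Step 3 – the column marginal.* In both cases put
$$
U=\int(\zeta-\theta)\,a\,dz_2+U_c.
$$
Integration by parts shows that $\int U=m$ and $V=\int(\zeta-\theta)\,b\,dz_2+V_c$. Since $\zeta-\theta\ge0$, subadditivity of $\hat g$ together with (3.4) and (3.9) yields (3.6).

By Poincaré's inequality and (3.5), there are affine functions $X^0,w^0$, whose gradients are the means of $\nabla X,\nabla w$ over $S$, such that
$$
\|X-X^0\|_{H^2(S)}^2+\|w-w^0\|_{H^2(S)}^2\le C\,e(B_4\setminus B_\tau). \tag{3.10}
$$
With $a_0=\partial_1X^0$, we claim that
$$
\|U-3\chi\|_{L^\infty}\le C\varepsilon_0,\qquad\|U-3a_0\chi\|_{H^1}^2\le C\big(e(B_4\setminus B_\tau)+R\big). \tag{3.11}
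$$
The first bound follows from (3.5) and, in case (ii), from (3.8) and $\tau K\le\varepsilon_0$. For the second, it suffices to estimate
$$
(U-3a_0\chi)'=\int\partial_1\zeta\,(a-a_0)\,dz_2+\int(\zeta-\theta)\,\partial_1a\,dz_2+\Big(U_c'-\int\partial_1\theta\,a\,dz_2\Big).
$$
The first term is controlled by (3.10).

In case (ii), the second term involves only $|z|\ge2\tau$ and is controlled by (3.5). The third is bounded by $CK$ and supported in $[-4\tau,4\tau]$, so its squared $L^2$-norm is at most $CR$.

In case (i), the third term vanishes. We split the second at $|z_2|=2\tau$. By the Cauchy–Schwarz inequality, the two parts have squared $L^2$-norms at most $Ce(B_4\setminus B_\tau)$ and $C\tau e(B_4)$. This proves (3.11).

*Step 4 – the comparison map.* Define on $Q$
$$
\tilde X=(1-\zeta)X+\int_{-2}^{z_1}(\partial_1\zeta\,X)(\xi,z_2)\,d\xi+\frac{P(z_2)}m\int_{-2}^{z_1}U\,d\xi,
$$
$$
\tilde w=(1-\zeta)w+\int_{-2}^{z_2}(\partial_2\zeta\,w)(z_1,\xi)\,d\xi+\frac{V(z_1)}m\int_{-2}^{z_2}P\,d\xi.
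$$
These functions belong to $W^{2,\infty}(Q)$. Because $\int U=\int P=m$, they coincide with $X,w$ near $\partial Q$. Moreover,
$$
(\tilde a,\tilde b):=(\partial_1\tilde X,\partial_2\tilde w)=(1-\zeta)(a,b)+\frac{P(z_2)}m\big(U(z_1),V(z_1)\big). \tag{3.12}
$$

The construction reproduces affine functions. Indeed, for any affine $X^0,w^0$ with $a_0=\partial_1X^0$ and $b_0=\partial_2w^0$,
$$
\tilde X-X^0=(1-\zeta)(X-X^0)+\int_{-2}^{z_1}\!\partial_1\zeta\,(X-X^0)+\frac Pm\int_{-2}^{z_1}\!(U-3a_0\chi)+\Big(\frac Pm-\frac{\chi(z_2)}3\Big)\int_{-2}^{z_1}\!3a_0\chi,
$$
$$
\tilde w-w^0=(1-\zeta)(w-w^0)+\int_{-2}^{z_2}\!\partial_2\zeta\,(w-w^0)+\big(V-3b_0\chi(z_1)\big)\int_{-2}^{z_2}\!\frac Pm+3b_0\chi(z_1)\int_{-2}^{z_2}\!\Big(\frac Pm-\frac\chi3\Big).
$$
Here
$$
P-3a_0\chi=-\int\partial_1\zeta\,(X-X^0)\,dz_1,\qquad V-3b_0\chi=-\int\partial_2\zeta\,(w-w^0)\,dz_2,
$$
and $m-9a_0=\int(P-3a_0\chi)$.

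We use these identities twice. The choice $(X^0,w^0)=(z_1,\sigma z_2)$, with (3.5) and (3.11), gives
$$
\|(\tilde X,\tilde w)-(z_1,\sigma z_2)\|_{W^{1,\infty}(Q)}\le C\varepsilon_0.
$$
The choice made in (3.10), with (3.11), gives
$$
\int_Q|\nabla^2\tilde X|^2+|\nabla^2\tilde w|^2\,dz\le C\big(e(B_4\setminus B_\tau)+R\big).
$$

Fix $\varepsilon_0$ so small that $\tilde a\ge1/2$. On each horizontal segment of $Q$, the function $\tilde X$ is then increasing and has the same end values as $X$. Hence $z\mapsto(\tilde X(z),z_2)$ is a diffeomorphism of $Q$ onto $D$. Define
$$
\tilde y\big(\tilde X(z),z_2\big)=\big(z_1,\tilde w(z)\big)\ \text{ for }z\in Q,\qquad\tilde y=y\ \text{ outside }D.
$$
The chain rule gives $|\nabla\tilde y|\le C$ on $D$, as well as (3.3).

*Step 5 – the barrier energy.* Using (3.4) for $\tilde y$, then (3.12) and subadditivity, and finally (3.6), we obtain
$$
\int_Dg(\det\nabla\tilde y)\,dx=\int_Q\hat g(\tilde a,\tilde b)\,dz\le\int_Q(1-\zeta)\,\hat g(a,b)\,dz+\int\hat g(U,V)\,dz_1\le\int_Dg(J)\,dx.
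$$
This is (3.2). ∎

## 4. Analysis of minimizers: positivity of the Jacobian

Assume (2.2) and (1.2). Fix an interior minimizer $y$ and a disc $\omega\Subset\Omega$. From now on, constants may depend on $\mathscr H$, $W$, $f$, $y$ and $\omega$, but never on the truncation index $k$ introduced below. Theorem 1(a) will follow from Lemmas 2–3 and Propositions 1–2.

If the limit in (2.2b) were finite, $h$ would be bounded by a power of $1/J$ near zero, contrary to (1.2). So the limit is $-\infty$. Thus, for every $q>0$, the function $J^qh(J)$ is decreasing near zero, and
$$
J^{-q}\le C_q\big(1+h(J)\big)\qquad\text{for all }J>0.
$$
For small $r>0$, define $\delta(r)$ by
$$
h(\delta(r))=r^{-3}. \tag{4.1}
$$
The function $\delta$ is increasing. For every $c>0$, monotonicity of $J^{3/c}h(J)$ gives $r_c>0$ such that
$$
\delta(\rho)\ge(\rho/r)^c\,\delta(r)\qquad\text{for }0<\rho\le r\le r_c. \tag{4.2}
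$$
In particular, $\delta(r)/r\to\infty$ as $r\to0$. Since $\delta(\exp(-t))>J$ is equivalent to $3t<\log h(J)$, Fubini's theorem turns (1.2) into
$$
\int^\infty\delta(\exp(-t))\,dt=\infty. \tag{4.3}
$$

**Truncation of the barrier.** Let $h_k$ equal $h$ on $[1/k,\infty)$ and equal the tangent of $h$ at $1/k$ on $(-\infty,1/k]$. Take a smooth nondecreasing function $\phi$ with $\phi=0$ on $(-\infty,1]$ and $\phi=1$ on $[2,\infty)$. Put
$$
W_k(F)=\phi(k\det F)\,W_0(F)+h_k(\det F),
$$
$$
\mathcal E_k(v)=\int_\omega\mathscr H(\nabla^2v)+W_k(\nabla v)-f\cdot v+|v-y|^2\,dx.
$$
Then $0\le W_k\uparrow W$ on $\mathbb R^{2\times2}$. Each $W_k$ is of class $C^1$, with a derivative of polynomial growth.

**Lemma 2 (Approximate minimizers).** *The functional $\mathcal E_k$ has a minimizer $y_k$ on $y+H^2_0(\omega;\mathbb R^2)$. It belongs to $C^2(\omega;\mathbb R^2)$ and satisfies*
$$
\|y_k\|_{H^2(\omega)}+\int_\omega h_k(\det\nabla y_k)\,dx\le C. \tag{4.4}
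$$
*Moreover, $y_k\to y$ strongly in $H^2(\omega;\mathbb R^2)$.*

*Proof.* Existence follows by the direct method. Let $\mathcal E_\omega$ denote (1.1) with the integral taken over $\omega$. Then $\mathcal E_k(y_k)\le\mathcal E_k(y)\le\mathcal E_\omega(y)$, which gives (4.4).

The Euler–Lagrange system of $\mathcal E_k$ is a fourth-order elliptic system with constant coefficients. Its right-hand side lies in $W^{-1,p}$ for all $p<\infty$. Hence $y_k\in W^{3,p}_{\rm loc}$ for all such $p$, and so $y_k\in C^2$.

Let $y_\infty$ be a weak subsequential limit. For every $j$,
$$
\liminf_{k}\int_\omega W_k(\nabla y_k)\,dx\ge\int_\omega W_j(\nabla y_\infty)\,dx.
$$
By monotone convergence, $\mathcal E_\omega(y_\infty)+\|y_\infty-y\|_{L^2}^2\le\mathcal E_\omega(y)$. Minimality of $y$ forces $y_\infty=y$. The same inequalities then give $\int_\omega\mathscr H(\nabla^2y_k)\to\int_\omega\mathscr H(\nabla^2y)$, which implies strong convergence. ∎

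**Lemma 3 (Caccioppoli-type estimates).** *There are $C_1\ge1$ and $r_*>0$ with the following property. Let $B_r(x)\Subset\omega$, $r\le r_*$ and $0<\rho\le r/16$. Let $F_0\ne0$ and $\lambda=\|F_0\|_{\rm op}$. All discs below are centred at $x$, and $e$ refers to $y_k$.*

(i) *If $|\nabla y_k-F_0|\le\varepsilon_0\lambda$ on $B_r$, then*
$$
e(B_{r/4})\le C_1\Big(e(B_r\setminus B_\rho)+\frac\rho r\,e(B_r)+r\Big).
$$

(ii) *Put $K=1+\lambda^2/\delta(\rho)$. If $|\nabla y_k-F_0|\le\varepsilon_0\lambda$ on $B_r\setminus B_\rho$ and $4K^2\rho/r\le\varepsilon_0$, then*
$$
e(B_{r/4})\le C_1\Big(e(B_r\setminus B_\rho)+\lambda^2K^2\frac\rho r+r\Big).
$$

*Proof.* Write $F_0=\lambda R_1\operatorname{diag}(1,\sigma)R_2$ with $R_1,R_2\in{\rm SO}(2)$ and $|\sigma|\le1$. We apply Lemma 1 to
$$
\xi\mapsto\frac4{\lambda r}R_1^\top y_k\Big(x+\frac r4R_2^\top\xi\Big),
$$
with $\tau=4\rho/r$, $g(J)=h_k(\lambda^2J)$ and $J_0=1/(k\lambda^2)$.

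In case (ii) we must check (3.1). If $J_0<1/K$, then $1/k<\lambda^2/K\le\delta(\rho)$, and so $g(1/K)=h(\lambda^2/K)\ge\rho^{-3}$. The second alternative of (3.1) then follows from (4.4), because $|B_\rho|\rho^{-3}$ exceeds the constant in (4.4) when $r_*$ is small.

Scaling back, we obtain a set $D$ with $B_{r/4}\subset D\Subset B_r$ and a competitor $\tilde y$ with $|\nabla\tilde y|\le C\lambda$ on $D$. Its Jacobian $\tilde J$ satisfies
$$
\int_Dh_k(\tilde J)\,dx\le\int_Dh_k(\det\nabla y_k)\,dx\le C.
$$
We have $|\nabla y_k|\ge\lambda/2$ on $B_r\setminus B_\rho$, and $\nabla y_k$ is bounded in $L^{2s}(\omega)$. Hence $r(1+\lambda)^s\le C$. In particular, $\tilde y$ and $y_k$ are uniformly bounded, so the last two terms of $\mathcal E_k$ contribute at most $Cr$ on $D$.

By (2.2a) and the Cauchy–Schwarz inequality,
$$
\int_D\phi(k\tilde J)\,W_0(\nabla\tilde y)\,dx\le Cr^2(1+\lambda)^s+Cr\Big(\int_{D\cap\{\tilde J>1/k\}}\tilde J^{-2s}dx\Big)^{1/2}\le Cr.
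$$
Here we used $\tilde J^{-2s}\le C(1+h_k(\tilde J))$ where $\tilde J>1/k$.

Therefore $\mathcal E_k(y_k)\le\mathcal E_k(\tilde y)$ implies $e(D)\le C\int_D|\nabla^2\tilde y|^2dx+Cr$. Both assertions now follow from (3.3). ∎

We shall use three elementary bounds on circle means of a gradient $F\in H^1$:
$$
|(F)_{x,r}-(F)_{x,\rho}|^2\le\log(r/\rho)\;e\big(B_r(x)\setminus B_\rho(x)\big), \tag{4.5a}
$$
$$
|(F)_{x',t/4}-(F)_{x,t}|^2\le C\,e\big(B_{2t}(x)\setminus B_{t/2}(x)\big)\quad\text{if }|x'-x|=t, \tag{4.5b}
$$
$$
|(F)_{x',t}-(F)_{x,t}|^2\le C\,e\big(B_{2t}(x)\big)\quad\text{if }|x'-x|\le t. \tag{4.5c}
$$
The first follows by integrating along rays. The other two follow from the trace and Poincaré inequalities.

**Proposition 1 (From one annulus to a uniform bound).** *There are $\varepsilon_1,r_1>0$ with the following property. Let $B_{r_0}(x_0)\Subset\omega$ with $r_0\le r_1$. Let $F_0\ne0$, $\lambda=\|F_0\|_{\rm op}$ and $K_0=1+\lambda^2/\delta(r_0)$. Let $L\ge5$ and $\eta>0$ satisfy*
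$$
L\eta\le\varepsilon_1,\qquad K_0^2\exp(-L/2)\le\eta,\qquad r_0\le\lambda^2\eta. \tag{4.6}
$$
*Suppose that, for some $k$, the map $y_k$ with gradient $F$ satisfies*
$$
e\big(B_{r_0}(x_0)\setminus B_{r_0\exp(-L)}(x_0)\big)\le\lambda^2\eta,\qquad|(F)_{x_0,r_0}-F_0|\le\varepsilon_0\lambda/4. \tag{4.7}
$$
*Then $|\nabla y_k-F_0|\le\varepsilon_0\lambda$ on $B_{r_0/16}(x_0)$.*

*Proof.* Fix an integer $M\ge48C_1$. Put $c=1/(20M)$ and $r_1=\min(r_*,r_c)$, and set
$$
L_n=2^nL,\qquad\eta_n=8^{-n}\eta.
$$
We say that a pair $(x,r)$ is *of generation $n$* if
$$
B_r(x)\subset B_{r_0}(x_0),\qquad r_0\exp(-4ML_n)\le r\le8^{-n}r_0, \tag{4.8a}
$$
$$
e\big(B_r(x)\setminus B_{r\exp(-L_n)}(x)\big)\le\lambda^2\eta_n, \tag{4.8b}
$$
$$
|(F)_{x,r}-F_0|\le(1-2^{-n-1})\,\varepsilon_0\lambda/2. \tag{4.8c}
$$
The pair $(x_0,r_0)$ is of generation 0. It therefore suffices to prove, for every $n$, the statement

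$(\mathrm P_n)$: for every pair $(x,r)$ of generation $n$, $|F-F_0|\le\varepsilon_0\lambda$ on $B_{r/16}(x)$.

For fixed $k$, the gradient $F$ is uniformly continuous on $B_{r_0}(x_0)$. So $(\mathrm P_n)$ holds for all large $n$, by (4.8a) and (4.8c). We now assume $(\mathrm P_{n+1})$ and deduce $(\mathrm P_n)$. Let $(x,r)$ be of generation $n$.

*Step 1 – passing to the next generation.* Suppose that a disc $B_t(x')\subset B_r(x)$ satisfies
$$
\tfrac12r\exp(-L_n)\le t\le\tfrac18r,\qquad e(B_t(x'))\le6C_1\lambda^2\eta_n,\qquad|(F)_{x',t}-(F)_{x,r}|\le C_2\lambda\sqrt{L_n\eta_n}. \tag{4.9}
$$
The constant $C_2$ will be supplied by Steps 2 and 4. It depends only on $C_1$ and on the constants in (4.5). We claim that then $|F(x')-F_0|\le\varepsilon_0\lambda$.

Consider the $M$ disjoint annuli about $x'$ with outer radii $t\exp(-iL_{n+1})$, $0\le i<M$, each of logarithmic width $L_{n+1}$. One of them, with outer radius $r'$, has energy at most $6C_1\lambda^2\eta_n/M\le\lambda^2\eta_{n+1}$. Its radius satisfies $r'\le8^{-n-1}r_0$ and
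$$
\log(r_0/r')\le4ML_n+L_n+1+(M-1)L_{n+1}\le4ML_{n+1}.
$$
By (4.9) and (4.5a),
$$
|(F)_{x',r'}-(F)_{x,r}|\le\big(C_2+\sqrt{12MC_1}\big)\,\lambda\,2^{-n}\sqrt{L\eta}.
$$
Fix $\varepsilon_1\le\varepsilon_0/16$ so small that the right-hand side is at most $2^{-n-3}\varepsilon_0\lambda$. Then $(x',r')$ is of generation $n+1$, and the claim follows from $(\mathrm P_{n+1})$.

*Step 2 – the uniform bound on an annulus.* Put $\rho=2r\exp(-L_n)$. If $\rho\le|x'-x|\le r/2$, then (4.9) holds with $t=|x'-x|/4$, by (4.8b), (4.5a) and (4.5b). Hence
$$
|F-F_0|\le\varepsilon_0\lambda\qquad\text{on }B_{r/2}(x)\setminus B_\rho(x).
$$

*Step 3 – the energy inside.* By (4.8a), $\rho\ge r_0\exp(-5ML_n)$. By (4.2), the number $K=1+\lambda^2/\delta(\rho)$ is therefore at most $K_0\exp(L_n/4)$. Using (4.6) and $L\ge5$, we get
$$
K^2\exp(-L_n)\le K_0^2\exp(-L_n/2)\le\eta\exp(-nL/2)\le\eta_n.
$$
Also $r\le8^{-n}r_0\le\lambda^2\eta_n$.

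Since $16\eta_n\le\varepsilon_0$, Lemma 3(ii) applies with outer radius $r/2$ and inner radius $\rho$. It gives
$$
e(B_{r/8}(x))\le6C_1\lambda^2\eta_n.
$$

*Step 4 – the uniform bound inside.* For $x'\in B_{r/16}(x)$, condition (4.9) now holds with $t=r/16$, by Step 3, (4.8b), (4.5a) and (4.5c). Step 1 then yields $(\mathrm P_n)$. ∎

**Proposition 2 (Existence of a suitable annulus).** *For every $x_0\in\omega$ there are $r_0$, $F_0$, $L$ and $\eta$, satisfying the requirements of Proposition 1, such that (4.7) holds for all large $k$.*

*Proof.* In this proof, $e$, $F$ and $J$ refer to $y$. Choose $L_*\ge5$ such that $L^5\exp(-L/2)\le\varepsilon_1$ for all $L\ge L_*$. Then choose a small $\kappa$ with $0<\kappa\le\varepsilon_1/(10L_*^2)$, and after that a large $t_1$.

By (4.3), the continuous function
$$
t\mapsto e\big(B_{\exp(-t)}(x_0)\big)+\kappa\int_{t_1}^t\delta(\exp(-u))\,du
$$
tends to infinity. It therefore attains its minimum over $[t_1,\infty)$ at some $t_0$. Put $r_0=\exp(-t_0)$ and $\delta_0=\delta(r_0)$. Since $\delta$ is increasing,
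$$
e\big(B_{r_0}(x_0)\setminus B_{r_0\exp(-L)}(x_0)\big)\le\kappa L\delta_0\qquad\text{for every }L>0. \tag{4.10}
$$
For $t_1$ large we have $B_{r_0}(x_0)\Subset\omega$ and $r_0\le\min(r_1,\kappa\delta_0)$.

Let $F_0=(F)_{x_0,r_0}$ and $\lambda=\|F_0\|_{\rm op}$. Let $A$ be the annulus in (4.10) with $L=1$. For $t_1$ large, the mean of $h(J)$ over $A$ is at most $Cr_0^{-2}\le r_0^{-3}$. By Jensen's inequality and (4.1), the mean of $J$ over $A$ is at least $\delta_0$.

Using $2J\le|F|^2$, the trace and Poincaré inequalities, and (4.10), we obtain
$$
2\delta_0\le\frac1{|A|}\int_A|F|^2dx\le4\lambda^2+C\kappa\delta_0,
$$
with an absolute constant $C$. For $\kappa$ small, this gives $\lambda^2\ge\delta_0/4$, and hence $K_0\le5\lambda^2/\delta_0$.

Now take $L=L_*\sqrt{K_0}$ and $\eta=\varepsilon_1/L$. Then $K_0^2\exp(-L/2)\le L^4\exp(-L/2)\le\eta$, and
$$
r_0\le\kappa L\delta_0\le\frac{5\kappa L_*^2\lambda^2}L\le\frac{\lambda^2\eta}2.
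$$
Thus (4.6) holds, and $y$ satisfies both inequalities in (4.7) strictly. By the strong convergence in Lemma 2, so does $y_k$ for all large $k$. ∎

*Proof of Theorem 1(a).* Let $x_0\in\omega$. By Propositions 1 and 2, $|\nabla y_k-F_0|\le\varepsilon_0\lambda$ on $B_{r_0/16}(x_0)$ for all large $k$. So Lemma 3(i) applies to every disc $B_r(x)$ with $x\in B_{r_0/32}(x_0)$ and $r\le r_0/32$.

Take $\rho=\vartheta r$ with $\vartheta=1/(16C_1)$, and add $C_1e(B_{\vartheta r})$ to both sides of the estimate. This gives
$$
e(B_{\vartheta r}(x))\le\frac{C_1+1/16}{C_1+1}\,e(B_r(x))+r.
$$
By iteration, $e(B_r(x))\le Cr^{2\alpha}$, where $\alpha>0$ and $C$ do not depend on $x$, $r$ or $k$. The same bound holds for $y$. By Morrey's Dirichlet growth theorem [11], $\nabla y$ is of class $C^{0,\alpha}$ near $x_0$.

We finish with the argument of Healey and Krömer [6]. If $J(x_0)=0$, then $J(x)\le C|x-x_0|^\alpha$, so $J^{-2/\alpha}$ is not integrable near $x_0$. This contradicts $J^{-2/\alpha}\le C(1+h(J))\in L^1$.

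Since $\omega$ and $x_0$ were arbitrary, $\nabla y$ is continuous and $J>0$ throughout $\Omega$. For $v\in C_c^\infty(\Omega;\mathbb R^2)$, the function $t\mapsto\mathcal E(y+tv)$ is therefore finite and differentiable near zero, which gives (2.4).

Finally, $DW(\nabla y)$ is locally bounded, so linear elliptic regularity gives $y\in W^{3,p}_{\rm loc}$ for all $p<\infty$. For smooth data, the usual bootstrap gives $y\in C^\infty$. ∎

## 5. Necessity of the condition (1.2): branching under smooth loads

*Proof of Theorem 1(b).* Assume that the integral in (1.2) is finite. We identify $\mathbb R^2$ with $\mathbb C$ and use polar coordinates $(r,\varphi)$.

*Step 1 – a branch point of finite energy.* For large $t$, put
$$
d(t)=\inf\{J>0:\ h(J)\le\exp t\}+\exp(-t/s).
$$
This function is nonincreasing. By Fubini's theorem and the failure of (1.2), it is integrable at infinity.

Average $\sqrt d$ over $[t-1,t]$ against a fixed smooth probability kernel, and modify the result on a bounded interval. This produces a smooth, positive, nonincreasing function $\gamma$ on $[0,\infty)$ such that
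$$
\gamma=1\text{ on }[0,1],\qquad\gamma^2\ge d\text{ for large }t,\qquad\gamma,\gamma',\gamma''\in L^2\cap L^\infty.
$$
On $B_1$, put $w=\gamma(-\log r)\,r\exp(2i\varphi)$. Then
$$
|\nabla w|\le C,\qquad|\nabla^2w|\le\frac Cr\big(\gamma+|\gamma'|+|\gamma''|\big),\qquad\det\nabla w=2\gamma(\gamma-\gamma')\ge2\gamma^2.
$$
In particular, $w\in H^2(B_1;\mathbb R^2)$.

The map $\operatorname{diag}(1,1/2)\,w$ agrees with the identity to first order at $(1,0)$. A cut-off on a small disc about this point changes it arbitrarily little in $C^1$ and makes it equal to the identity nearby. Call the resulting map $v_*$. It has the following properties:

- $v_*$ is the identity on an arc $\Gamma_1\subset\partial B_1$;
- $\det\nabla v_*>0$ on $\overline{B_1}\setminus\{0\}$;
- $\det\nabla v_*\ge d(-\log r)$ near the origin.

By (2.2a) and the definition of $d$, it follows that $W(\nabla v_*)\le C/r$, which is integrable.

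*Step 2 – stability of the branch point.* Equip $\mathscr V=\{v\in H^2(B_1;\mathbb R^2):v=0\text{ on }\Gamma_1\}$ with the Hilbert norm given by $\|v\|^2=\int_{B_1}\mathscr H(\nabla^2v)\,dx$. It is equivalent to the $H^2$-norm, because $\Gamma_1$ does not lie on a line.

Write $\partial=(\partial_1-i\partial_2)/2$, so that $|\partial v|^2\ge\det\nabla v$. For $1/2\le r\le3/4$ we have $\partial w=\frac32\exp(i\varphi)$. The matrix $\operatorname{diag}(1,1/2)$ is connected to the identity through matrices of positive determinant. Hence $\partial v_*$ also has winding number one on these circles.

By Fubini's theorem and the embedding $H^1(S^1)\subset C(S^1)$, there is $\eta_0>0$ with the following property. If $v\in\mathrm{id}+\mathscr V$ and $\|v-v_*\|\le4\eta_0$, then $\partial v$ is continuous, nonzero and of winding number one on some circle $\partial B_r$ with $1/2<r<3/4$.

For such $v$ we have $\operatorname{ess\,inf}_{B_{3/4}}\det\nabla v=0$. Otherwise $\partial v/|\partial v|$ would belong to $H^1(B_r;S^1)$. Such a map has a real phase in $H^1(B_r)$ by [3], so its boundary values have degree zero.

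*Step 3 – the load.* The Riesz representatives in $\mathscr V$ of the functionals $v\mapsto\int f_0\cdot v\,dx$, with $f_0\in C_c^\infty(B_1;\mathbb R^2)$, form a dense subspace. We can therefore choose such an $f_0$ and a map $v_0\in\mathrm{id}+\mathscr V$ with $\|v_0-v_*\|\le\eta_0$ and
$$
\int_{B_1}\mathscr H(\nabla^2v)-f_0\cdot v\,dx=\|v-v_0\|^2+c_0\qquad\text{for all }v\in\mathrm{id}+\mathscr V,
$$
where $c_0$ is a constant.

Take $\Omega=B_\ell$, $\Gamma=\ell\,\Gamma_1$ and $f(x)=\ell^{-3}f_0(x/\ell)$. For $y(x)=\ell\,v(x/\ell)$,
$$
\mathcal E(y)=c_0+\|v-v_0\|^2+\ell^2\int_{B_1}W(\nabla v)\,dx.
$$
For $\ell$ small, the choice $v=v_*$ gives $\min\mathcal E\le c_0+2\eta_0^2$.

If the Jacobian of $y$ is locally bounded away from zero, then $\|v-v_*\|>4\eta_0$ by Step 2, and so $\mathcal E(y)\ge c_0+9\eta_0^2$. The identity is such a deformation and has finite energy. This proves (2.5). ∎
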